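# Mean-field behaviour of Poisson-Voronoi percolation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the phase transition of Poisson-Voronoi percolation on $\mathbb R^d$ for large $d$. We prove the triangle condition and show that the critical exponents $\gamma,\beta,\delta$ take their mean-field values $1,1,2$. We also show that the critical probability is the reciprocal of the mean degree, up to a relative error that is exponentially small in $d$.

## 1 Introduction and statement of main results

Take a homogeneous Poisson point process on $\mathbb R^d$. The Voronoi cell of one of its points consists of all locations having that point as a nearest point of the process. Each cell is independently black with probability $p$ and white otherwise. The critical probability $p_c=p_c(d)$ is the infimum of those $p$ for which an unbounded black cluster appears with positive probability.

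Add the origin $o$ to the process as a black point. Let $\mathcal C$ be the set of points whose cells make up its black cluster, and let $D=D(d)$ be the expected number of cells adjacent to its cell. Let $\tau(x)$ be the probability that $o$ and $x$ lie in the same black cluster when both are added as black points.

Universality predicts that in high dimensions $|\mathcal C|$ behaves near $p_c$ like the size of a branching process. We confirm this prediction.

**Theorem 1.** *For every sufficiently large $d$ the following hold, with implicit constants depending only on $d$.*

1. *$\mathbb E_p|\mathcal C|\asymp (p_c-p)^{-1}$ for $p<p_c$.*
2. *$\mathbb P_p(|\mathcal C|=\infty)\asymp p-p_c$ for $p\ge p_c$.*
3. *$\mathbb P_{p_c}(|\mathcal C|\ge n)\asymp n^{-1/2}$ for $n\ge1$.*
4. *At $p=p_c$ the triangle condition holds: $\iint\tau(x)\tau(y-x)\tau(y)\,dx\,dy<\infty$.*

The proof also locates the critical point and gives the constant in part 1.

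**Theorem 2.** *There is a $c>0$ such that, as $d\to\infty$ and uniformly in $p<p_c$,*
$$p_c=\frac{1+O(e^{-cd})}{D},\qquad \mathbb E_p|\mathcal C|=\bigl(1+O(e^{-cd})\bigr)\frac{p_c}{p_c-p}.$$

The lower bound in part 2 is due to Duminil-Copin, Raoufi and Tassion [11]. To our knowledge, none of the three exponents had been determined for any $d\ge3$.

For the critical probability, Balister, Bollobás and Quas [2] proved that $2^{-d}/(9d\log d)\le p_c\le C2^{-d}\sqrt d\log d$ for large $d$. We understand that Conijn, Irlbeck, Kabluchko and Müller have announced the first-order asymptotics $p_c\sim e/(d2^d)$. We have not seen a written proof and do not use that result. An exact formula for $D$ was found by Kabluchko [18].

**Related work.** For Bernoulli percolation, Aizenman and Newman [1] introduced the triangle condition, and it implies the mean-field exponents [1, 3]. Hara and Slade [14] verified it on $\mathbb Z^d$ for large $d$ by the lace expansion, and Fitzner and van der Hofstad [12] reached $d\ge11$. The closest continuum results concern the random connection model [7, 15], whose edges are independent given the points. Approaches without the lace expansion appear in [5, 9, 10].

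The usual proofs rely on the BK inequality [4]. For the Voronoi model no such inequality is available once we average over the tessellation, an obstacle pointed out in [11]. Work on the critical Euclidean Voronoi model has concentrated on the plane, where $p_c=1/2$ [6] and where a recent preprint establishes Cardy's formula [21].

Our starting point is the paper of Hansen and Müller [13] on hyperbolic Poisson-Voronoi percolation at small intensity. They attach to each edge a *certificate*, a region that suffices to verify the edge. By jumping to the last contact with earlier certificates, they extract from a badly behaved path a *linked sequence of chunks*, each of which pays for a rare event. Irlbeck and Müller [17] use a related reduction of paths. Both papers count paths, so they work at a distance from the critical point. We adapt the idea to work arbitrarily close to it.

**Sketch of the main ideas used in the proof.** Let $t$ be the expected number of black neighbours of a point, in a sense made precise below. We show that $\partial\tau/\partial t$ is very close to $\tau*\tau$. By Russo's formula, this amounts to showing that the two arms leaving a pivotal point are nearly independent.

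The difficulty is that an empty ball certifying an edge of one arm also helps the other arm. We therefore cut both arms at their last contact. The two tails then have disjoint certificates, and the initial parts close up into a *ring*.

The main estimate is that the probability of a ring with $N$ edges decays like a high power of $N$. If a long stretch of the ring has no distant contacts, it can be cut into independent pieces in very many ways. The expected number of such cuttings is not large, so this case is unlikely. If distant contacts occur everywhere, we extract a linked sequence of chunks, each containing a shorter ring, and use induction.

These arguments need a priori bounds on $\tau$. A short Fourier argument recovers stronger bounds from the differential inequality, and a continuity argument takes us up to $p_c$. The comparison with $\tau*\tau$ goes back to [1], and bootstraps of this general kind appear in [9, 10]. The step from $\gamma$ to $\beta$ and $\delta$ follows Hutchcroft [16], who builds on Dewan and Muirhead [8].

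**Structure of the paper.** Section 2 fixes notation and lists the tools we use. Section 3.1 develops certificates and Section 3.2 treats rings. Sections 3.3 and 3.4 bound $\partial\tau/\partial t$ from above and from below. Section 3.5 closes the bootstrap and Section 3.6 deduces the theorems. Section 4 lists some open problems.

## 2 Notation and preliminaries

Throughout, $d$ is sufficiently large. The letters $c,C$ denote positive absolute constants that may change from line to line. In particular they do not depend on the integers $A,m,j$ introduced later, unless a subscript says so.

### 2.1 Vacant balls

Balls are open, and $\mathrm{vol}$ is Lebesgue measure scaled so that a ball of radius $r$ has volume $r^d$. From now on $dx$ stands for the measure $\mathrm{vol}/D$. Convolutions and $L^q$ norms refer to $dx$, and we identify a function $g$ with the measure $g\,dx$.

The white points $W$ and the black points $B$ form independent Poisson processes with intensity measures $\mathrm{vol}$ and $t\,dx$. Up to scaling, this is the model above with $p=t/(D+t)$. Let $t_c$ correspond to $p_c$. A function of $\omega=(B,W)$ is *increasing* if it increases with $B$ and decreases with $W$.

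A ball is *vacant* if it contains no white point. Two black points are *adjacent* if some vacant ball contains both. Almost surely this relation has the same components as the black Voronoi cells. Indeed, if two cells meet, then by general position a small perturbation of the corresponding empty ball contains just their two points. Conversely, if a vacant ball contains a black point $x$, then every location on the segment from $x$ to its centre is closer to $x$ than to $W$, and so is black.

A *path* is a sequence of distinct black points $v_0,\dots,v_n$, with $n\ge0$, together with vacant balls $\beta_i\supseteq\{v_{i-1},v_i\}$ of rational centre and radius. It is an *$N$-path* if $n\le N$ and all its balls have volume at most $N$. Its *rank* is the least integer $N\ge d^2$ for which it is an $N$-path. Whenever we speak of paths from or through a prescribed point, that point is added as a black point.

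We write
$$\chi=\chi(t)=\int\tau_t(x)\,dx,\qquad T=\delta_o+t\tau_t .$$
By the Mecke formula, $\chi(0)=1$ and $T=\mathbb E\sum_{a\in\mathcal C}\delta_a$. We define $T_N$ in the same way using only $N$-paths. Let $V(x)$ be the supremum of the volumes of the vacant balls containing $x$.

**Lemma 3.** *We have $\mathbb P(V(o)>s)\le e^{-s/4}$ for $s\ge d^2$. Moreover $2^d\le D\le 2d^22^d$.*

**Proof.** Put $r=s^{1/d}$. If $V(o)>s$, then some vacant ball of radius $r$ has its centre within distance $r$ of $o$. The possible centres have an $r/(2d)$-net with at most $(4d+1)^d$ points. Some point of the net is the centre of a vacant ball of volume $s(1-\frac1{2d})^d\ge s/2$. A union bound gives the first claim.

Put $s=(\|x\|/2)^d$. The closed ball with diameter $ox$ shows that $\tau_0(x)\ge e^{-s}$. The first claim shows that $\tau_0(x)\le e^{-s/4}$ if $s\ge d^2$. Now integrate, using $D=\int\tau_0\,d\mathrm{vol}$. ∎

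Let $\psi_N$ be the indicator of the ball of radius $2N^{1/d}$ around $o$. Then $\|\psi_N\|_1\le N$, and $\psi_N(y-x)=1$ for every edge $xy$ of an $N$-path.

### 2.2 Poisson point processes

We use the following standard facts. See [20] for the first three and [19, Appendix A] for the last.

* *Mecke formula.* The expectation of a sum over $k$-tuples of distinct Poisson points is obtained by adding $k$ points to the process and integrating over their positions. It implies the mass transport principle: for a translation-invariant $f\ge0$ we have $\mathbb E\sum_{x}f(o,x)=\mathbb E\sum_xf(x,o)$, the sums being over black points.
* *Harris-FKG inequality.* Increasing functions of $\omega$ are positively correlated.
* *Russo's formula.* For an event determined by $W$ and the black points in a bounded region, the derivative of its probability in $t$ is the integral over $v$ of the change in probability caused by adding a black point at $v$.
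* *Strong Markov property.* Let $S(\omega)$ be a random compact set such that $S(\tilde\omega)=S(\omega)$ whenever $\tilde\omega$ agrees with $\omega$ on $S(\omega)$. Then replacing $\omega$ outside $S$ by an independent copy does not change its law.

### 2.3 The phase transition

**Theorem 4** ([11]). *Let $d\ge2$, and do not add any points. Then $0<p_c<1$. For $p<p_c$, the probability that $o$ is joined by a black curve to distance $R$ decays exponentially in $R$. For $p>p_c$, the probability that $o$ lies in an unbounded black cluster is at least $c_d(p-p_c)$.*

The last bound also holds for $\mathbb P_p(|\mathcal C|=\infty)$, by monotonicity. Furthermore $\chi(t)<\infty$ for $t<t_c$. To see this, let $\|x\|=4R$. Unless $V(o)$ or $V(x)$ exceeds $(R/2)^d$, a path from $o$ to $x$ gives a black crossing from radius $R$ to radius $3R$ without the added points. Cover the inner ball by unit balls and apply Harris-FKG and Theorem 4. This shows that $\tau$ decays exponentially.

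Call $v$ *pivotal* for $a,b$ if these two points are joined by a path when $v$ is added, but not otherwise. Let $Q(a,b)$ be the probability that $o$ is pivotal for $a,b$. For $t<t_c$ we have
$$\tau_t=\tau_0+\int_0^t\tau'_s\,ds,\qquad\text{where }\ \tau'(x):=\int Q(a,a+x)\,da. \tag{1}$$
This follows from Russo's formula in a large ball and dominated convergence, since $Q(a,b)\le\tau(a)$. In particular $t\mapsto\tau_t$ is locally absolutely continuous in $L^1$.

The next lemma is the entropy inequality of [8, 16], in our setting.

**Lemma 5.** *For $0<p<q<1$ and $n\ge1$,*
$$\mathbb P_q(|\mathcal C|\ge n)\le2\,\mathbb P_p(|\mathcal C|\ge n)+\frac{2(q-p)^2}{pq(1-q)}\,\mathbb E_p\min(|\mathcal C|,n).$$

**Proof.** Condition on the tessellation. Explore $\mathcal C$ by revealing one colour at a time, until it is complete or has $n$ points. If $R$ colours are revealed, then $p\,\mathbb E_pR\le\mathbb E_p\min(|\mathcal C|,n)$ by Wald's identity.

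By the chain rule, the relative entropy of the exploration under $p$ with respect to $q$ is at most $\mathbb E_pR\cdot(q-p)^2/(q(1-q))$. Relative entropy bounds $(\sqrt{\mathbb P_q(E)}-\sqrt{\mathbb P_p(E)})^2$ for every event $E$ determined by the exploration. This gives the claim conditionally, and we average. ∎

Take $p=p_c-s$ and $q=p_c+s$, and let $n\to\infty$. With Theorem 4 this gives
$$\chi(t)\to\infty\quad\text{as }t\nearrow t_c. \tag{2}$$

## 3 Proofs

Given an integer $m\ge2$, we call $t$ *good* if $0<t\le2$, $t<t_c$, and
$$(1-u)\,\chi(ut)\le2\quad\text{for all }0\le u\le1, \tag{G1}$$
$$\|g*T^{*(m+1)}\|_2\le2^d(\|g\|_1+\|g\|_2)\quad\text{for all }g\ge0. \tag{G2}$$
Most of our work goes into the following statement.

**Proposition 6.** *There are absolute constants $m$ and $c_0>0$ such that for every good $t$ there is a measure $H$ with*
$$t^2\,|\tau'-\tau*\tau|\le H*T*T,\qquad\int(1+\|x\|^2)\,dH\le e^{-c_0d}.$$

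Its proof is completed at the end of Section 3.4.

### 3.1 Certificates

Section 3.4 compares two independent copies of the model. We therefore let $\omega$ consist of two such copies, placed in two *layers* $\mathbb R^d\times\{1,2\}$. Each ball, and hence each path, lies in a single layer, but distances between points ignore the layers. The point $o$ is in the first layer. Mass transport applies to functions that are also invariant under exchanging the layers.

A *certificate* is a pair $\pi=(X,U)$, where $X$ is a finite set and $U$ is a finite list of rational balls. We also write $U$ for the union of these balls. The certificate *holds* if $X\subseteq B$ and $U\cap W=\emptyset$. For example, every path is a certificate that holds. We put
$$\omega^\pi=(B\cup X,\,W\setminus U),\qquad\nu_\pi=\sum_{x\in X}\delta_x+\mathrm{vol}|_U,\qquad|\pi|=|X|+\mathrm{vol}(U).$$
Two certificates are *disjoint* if their sets $X$ are disjoint and their sets $U$ are disjoint.

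Order the certificates by enumerating the countably many values of $(U,|X|,\lceil\max_{x\in X}\|x\|\rceil)$ and breaking ties lexicographically. If the members of a family have integer ranks, compare the ranks first. Whenever some member of a family holds, there is then a *first* member that holds.

**Lemma 7.** *Let $\mathcal P$ be a measurable family of certificates extending a fixed certificate $\pi_0$. Let $\pi$ be the first member that holds in $\omega^{\pi_0}$. If $F(\pi,\omega)\ge0$ is increasing in $\omega$, and $\tilde\omega$ is an independent copy of $\omega$, then*
$$\mathbb E[F(\pi,\omega^{\pi_0});\ \pi\text{ exists}]\le\mathbb E[F(\pi,\tilde\omega^{\pi});\ \pi\text{ exists}].$$

**Proof.** Sum over the possible values $\sigma$ of $\pi$. Apply the Mecke formula to the new points of $\sigma$, and condition on its balls being vacant. The left side becomes
$$\int\mathbb E[F(\sigma,\omega^\sigma);\ \text{no earlier member holds in }\omega^\sigma]\,\mu(d\sigma),$$
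for a measure $\mu$ that does not depend on $F$. The event inside is decreasing. By Harris-FKG we may replace $F(\sigma,\omega^\sigma)$ by its expectation, and this gives the right side. ∎

We will also use Lemma 7 inside sums over black points. In that case the Mecke formula first turns these points into part of $\pi_0$.

Call a family *open* if membership is preserved under small perturbations of $X$. In the next lemma, prescribed added points are left out of $X$. Its proof adapts the usual proof of the BK inequality [4].

**Lemma 8.** *Let $\mathcal P_1,\dots,\mathcal P_r$ be open families and $v\ge0$. Let $E$ be the event that there are $(X_i,U_i)\in\mathcal P_i$ that all hold, with the $X_i$ disjoint and $\sum_i\mathrm{vol}(U_i)-\mathrm{vol}(\bigcup_iU_i)\le v$. Then*
$$\mathbb P(E)\le e^v\prod_i\mathbb P(\text{some member of }\mathcal P_i\text{ holds}).$$

**Proof.** Take independent copies $(B_k,W_k)$, $k=1,\dots,r$, the first being $\omega$. On $E$ choose witnesses. With conditional probability at least $e^{-v}$, each $W_k$ misses the set of points lying in at least $k$ of the $U_i$. Let $E'$ be the event that witnesses with this extra property exist. Then $\mathbb P(E)\le e^v\mathbb P(E')$.

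Now consider finitely many sites $s$, with independent Bernoulli$(q_s)$ bits $\zeta_s^1,\dots,\zeta_s^r$. Let $\mathcal S_1,\dots,\mathcal S_r$ be families of sets of sites. For a tuple $(S_i)$ with $S_i\in\mathcal S_i$, consider two rules at a site $s$:

* the *shared rule* asks that $\zeta_s^1=\dots=\zeta_s^k=1$, where $k$ is the number of $i$ with $s\in S_i$;
* the *separate rule* asks that $\zeta_s^i=1$ whenever $s\in S_i$.

Changing from the shared to the separate rule at one site $s$ cannot decrease the probability that some tuple obeys all the rules. Indeed, fix the other bits, and let $k$ be the least multiplicity of $s$ among the tuples obeying the other rules. The conditional probability is $q_s^k$ before the change and at least $q_s^k$ after it.

As sites we take the dyadic cubes of side $2^{-n}$ in $[-n,n]^d$ and the atoms generated by the first $n$ rational balls. The $k$-th bit records that a cube meets $B_k$, or that an atom misses $W_k$. A member of $\mathcal S_i$ consists of the atoms of some $U$, together with cubes such that $(X,U)\in\mathcal P_i$ whenever $X$ consists of one point from each cube.

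By openness, $E'$ implies the event with all rules shared, for all large $n$. The event with all rules separate has probability at most the product in the statement. Fatou's lemma completes the proof. ∎

Next comes our version of the last-contact decomposition of [13].

**Lemma 9.** *Let $\pi=(X,U)$ be a certificate.*

1. *Summing over the black points $a\notin X$ joined to $X$ by a path in $\omega^\pi$, we have $\mathbb E\sum\delta_a\le\nu_\pi*t\tau$. If $a\in X$ is allowed, the bound is $\nu_\pi*T$. For $N$-paths it is $\nu_\pi*T_N$.*
2. *Summing over the pairs $(a,b)$ joined to $X$ by two disjoint paths in $\omega^\pi$, we have $\mathbb E\sum\delta_{(a,b)}\le(\nu_\pi*T)\otimes(\nu_\pi*T)$.*

**Proof.** Call the points of $X\cup(W\cap U)$ *anchors*. Their intensity measure is $\nu_\pi$. Consider a path $v_0,\dots,v_n$ in $\omega^\pi$ from $X$ to $a\notin X$, and let $\beta_i$ be its last ball that contains an anchor. Then $v_i,\dots,v_n\in B$, and the later balls are vacant in $\omega$.

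Shrink $\beta_i$ towards $v_i$ until it contains no anchor but has an anchor $z$ on its boundary. Shrink it slightly towards $z$ and then enlarge it very slightly. We obtain a rational ball inside $\beta_i$ that contains $v_i$ and exactly one anchor $z$. So $z$ is joined to $a$ in $\omega$, once $z$ is regarded as black. The Mecke formula for $a$ and for the white anchors gives part 1.

If we do this for two disjoint nontrivial paths, the results are disjoint and start from different anchors. Part 2 then follows from the Mecke formula and Lemma 8 with $v=0$. Pairs with a trivial path are covered by part 1. ∎

**Corollary 10.** *There is a bounded function $K\ge\tau_0$, independent of $t$, with $\|K\|_1\le d^3$ and $\tau\le\tau_0+tK*\tau$.*

**Proof.** For $x$ adjacent to $o$, let $\beta(x)$ be the first vacant rational ball containing both, ranked by $\lceil\mathrm{vol}\rceil$. Put
$$K=\int\mathbb E[\delta_x+\mathrm{vol}|_{\beta(x)};\ x\text{ adjacent to }o]\,dx.$$
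Its density lies between $\tau_0$ and $\tau_0+D$. Its mass is at most $1+d^2+\mathbb E[V(o)^2;V(o)>d^2]\le d^3$. A point of $\mathcal C\setminus\{o\}$ is either adjacent to $o$, or is joined to a black neighbour $x$ of $o$ by a nontrivial path avoiding $o$. Apply Lemmas 7 and 9 to the certificate $(\{x\},\beta(x))$. ∎

Fix an integer $N\ge d^2$. Let $\mathcal N_N(x)$ be the set of black points joined to $x$ by an $N$-path. A *move* between two black points is either an $N$-path or a *jump* over a distance less than $6N^{1/d}$. Let $\mathcal R_N(x)$ be the set of black points that can be reached from $x$ in at most $10^5$ moves.

**Lemma 11.** *Let $t$ be good. Then $T_N$ has mass at most $17N$, and*
$$\mathbb E|\mathcal N_N(o)|^j\le N^{C_j},\qquad\mathbb E|\mathcal R_N(o)|^2\le(2^dN)^C.$$
*If $\mathcal A$ is the set of black points having some invariant property, then*
$$\mathbb P(\mathcal N_N(o)\cap\mathcal A\ne\emptyset)\le N^C\,\mathbb P(o\in\mathcal A)^{1/2}, \tag{3}$$
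$$\mathbb P(\mathcal R_N(o)\cap\mathcal A\ne\emptyset)\le(2^dN)^C\,\mathbb P(o\in\mathcal A)^{1/2}. \tag{4}$$

**Proof.** We start with a thinning argument, as in [22]. Keep each black point with probability $u=1-\frac1{2N}$. An $N$-path survives with probability at least $1/2$. By (G1), the mass of $T_N$ is at most $1+2t\chi(ut)\le17N$.

Write $|\mathcal N_N(o)|^{j+1}$ as the sum of $|\mathcal N_N(o)|$ over $x_1,\dots,x_j\in\mathcal N_N(o)$. A union $\pi$ of $N$-paths from $o$ to these points has $|\pi|\le3jN^2$. Lemmas 7 and 9 give
$$\mathbb E|\mathcal N_N(o)|^{j+1}\le51jN^3\,\mathbb E|\mathcal N_N(o)|^j.$$

Let $\Delta(x)$ be the number of points within one move of $x$, including $x$. It is at most $|\mathcal N_N(x)|$ plus a Poisson variable of mean at most $4\cdot3^dN$. With $k=2\cdot10^5$, the quantity $|\mathcal R_N(o)|^2$ is at most the number of $k$-move walks with midpoint $o$. Let each such walk send unit mass from its midpoint to its first vertex of largest $\Delta$. Mass transport gives
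$$\mathbb E|\mathcal R_N(o)|^2\le(k+1)\,\mathbb E\Delta(o)^k\le(2^dN)^C.$$

Finally, mass transport gives $\mathbb E|\mathcal R_N(o)\cap\mathcal A|=\mathbb E[|\mathcal R_N(o)|;\,o\in\mathcal A]$. Cauchy-Schwarz yields (4), and (3) is proved in the same way. ∎

### 3.2 Counting rings

An *$N$-ring* is a cyclic sequence of at most $100$ vertex-disjoint paths, called *strands*, such that:

* each strand has at least one edge, and there are $N$ edges in total;
* all balls have volume at most $N$;
* each strand ends at distance less than $6N^{1/d}$ from the start of the next.

If $x$ and $y$ are vertices of the same $N$-ring, then $y\in\mathcal R_N(x)$.

**Proposition 12.** *For every integer $A$ there is an $m$ such that, for all large $d$, all good $t$ and all $N\ge d^2$,*
$$\mathbb P(o\text{ is a vertex of an }N\text{-ring})\le N^{-A}.$$

We prepare for the proof with four lemmas, assuming throughout that $t$ is good. For short rings the dimension does all the work.

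**Lemma 13.** *The bound of Proposition 12 holds for $d^2\le N\le4^{100d}$.*

**Proof.** In this range the factor in (4) is at most $C^d$. So rings with a ball of volume larger than $d^2$ contribute at most $C^de^{-d^2/8}$.

With $R=2d^{2/d}$ we have $\psi_{d^2}(x)\le\exp(d/2-d\|x\|^2/(2R^2))$. By Stirling's formula this Gaussian has integral at most $d^3$. Convolving Gaussians, we get
$$\|\psi_{d^2}^{*j}\|_\infty\le d^{3j}(e/j)^{d/2}.$$
Fix $j$. Each remaining ring has $j$ consecutive edges in one strand, with vertices $v_0,\dots,v_j$. The rest of the ring shows that $v_j\in\mathcal R_N(v_0)$ without using $v_1,\dots,v_{j-1}$. By the Mecke formula, the probability that $o$ plays the role of $v_0$ is at most $2^j\|\psi_{d^2}^{*j}\|_\infty\mathbb E|\mathcal R_N(o)|$. By (4), the total probability is at most
$$C^d\bigl(e^{-d^2/8}+(2d^3)^{j/2}(e/j)^{d/4}\bigr).$$
This is at most $4^{-100Ad}$ if we choose first $j$ and then $d$ large. ∎

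For the rest of this subsection, $N>4^{100d}$ and $\Lambda=\lceil N^{1/100}\rceil$. Thus $2^d\le\Lambda^{1/2}$, and the factor in (4) is at most $N^C$.

A *chord* of a path or ring is a pair of edges whose balls intersect. These two edges are its *ends*. A chord is *long* if its ends are more than $\Lambda$ steps apart along the path, or around the ring. Along a path we view a chord as an interval of edges, and call it *maximal* if no other chord contains it. Two consecutive edges of a path always form a chord.

A path is *clean* if it has at least $\Lambda^6$ edges, no long chords, and no balls of volume larger than $\Lambda$.

**Lemma 14.** *Let $x\ne y$ and let $\mathcal P$ be an open family. The probability that there is a clean path from $x$ to $y$, and a member of $\mathcal P$ that holds and is disjoint from it, is at most*
$$\Lambda^{-m}\,\mathbb P(\text{some member of }\mathcal P\text{ holds}).$$

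**Proof.** For each integer $1\le s\le\Lambda^5/5$, choose a maximal chord containing the edges numbered $4s\Lambda$ and $4s\Lambda+1$. These intervals are separated from each other and from the ends of the path. Delete any $m$ of them. By maximality, the $m+1$ remaining subpaths are pairwise disjoint. The endpoints on the two sides of a deleted interval are at distance less than $4\Lambda^{1/d}$.

Count the $2m$-tuples of new endpoints that arise in this way. On our event there are at least $\binom{\lfloor\Lambda^5/5\rfloor}m\ge\Lambda^{4m}$ of them.

Put $\psi=\psi_{2^d\Lambda}$, so that $\|\psi\|_1,\|\psi\|_2\le\Lambda^{3/2}$. By the Mecke formula and Lemma 8, the expected number of tuples is at most $\mathbb P(\text{some member of }\mathcal P\text{ holds})$ times
$$t^{2m}\bigl(\tau^{*(m+1)}*\psi^{*m}\bigr)(y-x)\le2^{m-1}\|\psi\|_1^{m-2}\,\|\psi\|_2\,\|\psi*T^{*(m+1)}\|_2\le\Lambda^{3m}.$$
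The last step uses (G2). Markov's inequality gives the lemma. ∎

An $N$-ring is *regular* if each of its balls has volume at most $\Lambda$ and meets at most $\Lambda^3$ of its balls, itself included. It is *dense* if every $\Lambda^7$ consecutive edges include an end of a long chord.

The next lemma is deterministic. It says that if a small part of a regular dense ring has been used up, a shorter ring can be found nearby in the remainder.

**Lemma 15.** *Let $\Gamma$ be a regular dense $N$-ring, and let $F$ be a nonempty set of at most $\Lambda^{22}$ of its edges. Then some edges of $\Gamma$ outside $F$ form an $N'$-ring $\Gamma'$ with $\Lambda\le N'\le100\Lambda^{15}$. Moreover, $\Gamma'$ can be reached from an endpoint of an edge of $F$ in at most $7\cdot10^4$ moves, each a jump or a subpath of $\Gamma$ with at most $\Lambda^{15}$ edges.*

**Proof.** Cut each strand into *blocks* of $\Lambda^{15}$ consecutive edges, allowing one shorter block per strand. Join two blocks if they are consecutive around the ring or contain the two ends of a chord. The resulting graph is connected and has maximum degree at most $\Lambda^{18}+2$. It has between $\Lambda^{84}$ and $\Lambda^{100}$ vertices. Call a block *spoiled* if it meets $F$.

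We first find a nonempty set $\mathcal V$ of full-length blocks whose closed neighbourhood $\mathcal V^+$ has three properties: it contains no spoiled block, it lies within distance $31000$ of the spoiled blocks, and $|\mathcal V^+|\le\Lambda|\mathcal V|$.

Suppose every block is within distance $30300$ of a spoiled one. Then take all full-length blocks at distance at least $2$ from the spoiled ones. Only $O(\Lambda^{40})$ blocks are excluded, so this works.

Otherwise, choose blocks at distances $300,600,\dots,30300$ from the set of spoiled blocks. The graph balls of radius $101$ around these $101$ blocks are disjoint and unspoiled. One of them contains no short block. Since there are at most $\Lambda^{100}$ blocks, one of its concentric balls of radius at most $100$ satisfies $|\mathcal V^+|\le\Lambda|\mathcal V|$.

By density, at least $\Lambda^8|\mathcal V|/2$ long chords have both ends in $\mathcal V^+$. For a given chord, at most $5\Lambda^4$ chords have an end within $\Lambda$ steps of one of its ends. We can therefore greedily select at least
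$$\Lambda^4|\mathcal V|/10\ge(\Lambda^2+1)|\mathcal V^+|$$
of these long chords, all of whose ends are more than $\Lambda$ steps apart.

The selected chords form a multigraph on $\mathcal V^+$. It has a cycle of length at most $100$, where loops and double edges count as cycles. Otherwise it would have a simple subgraph of minimum degree at least $\Lambda^2+1$, in which more than $\Lambda^{100}$ vertices lie at distance $50$ from any given vertex.

In each block of this cycle, take the subpath that begins and finishes with the two chord ends used by the cycle. These subpaths are vertex-disjoint, and each has between $\Lambda$ and $\Lambda^{15}$ edges. Consecutive ones end and start within distance $4\Lambda^{1/d}$ of each other. They form $\Gamma'$. A shortest route in the block graph supplies the required moves. ∎

**Lemma 16.** *Let $A$ exceed a suitable absolute constant. If the bound of Proposition 12 holds for all $N'$ with $\Lambda\le N'<N$, then $o$ is a vertex of a regular dense $N$-ring with probability at most $N^{-A-1}$.*

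**Proof.** Let $E$ be the event in question. It is increasing. We claim that for every certificate $\pi=(X,U)$ with $o\in X$ and $|\pi|\le\Lambda^{18}$,
$$\mathbb P(\omega^\pi\in E)\le e^{-\Lambda}+N^{-1}\sup_{\pi'}\mathbb P(\omega^{\pi'}\in E), \tag{5}$$
where $\pi'$ ranges over the extensions of $\pi$ with $|\pi'|\le|\pi|+\Lambda^{17}$. Applying (5) $A+2$ times, starting from $(\{o\},\emptyset)$, proves the lemma.

A *chunk at $z$* is a certificate $\sigma$ with $|\sigma|\le\Lambda^{17}$ that witnesses that $\mathcal R_N(z)$ contains a vertex of an $N'$-ring, for some $\Lambda\le N'<N$. Recall the anchors $X\cup(W\cap U)$. By the Mecke formula and (4), the probability that a chunk at some anchor holds in $\omega$ is at most
$$\Lambda^{18}N^C\Bigl(\sum_{N'\ge\Lambda}(N')^{-A}\Bigr)^{1/2}\le N^{-1}. \tag{6}$$

With probability at least $1-e^{-\Lambda}$ there are at most $\Lambda^{19}$ anchors. Suppose this is so, and let $\Gamma$ be a ring showing that $\omega^\pi\in E$. Let $F$ consist of the edges of $\Gamma$ whose balls contain an anchor. Then $1\le|F|\le\Lambda^{22}$. Every other edge of $\Gamma$ has its endpoints in $B$, and its ball is vacant in $\omega$.

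Apply Lemma 15, and keep the route only from its last visit to an endpoint of an edge of $F$. That vertex is either an anchor or a point of $B$ one jump away from an anchor. Together with $\Gamma'$, this gives a chunk at an anchor that holds in $\omega$.

Now condition on $W\cap U$, which is independent of $\omega^\pi$. Consider the certificates $\pi\cup\sigma$, where $\sigma$ is a chunk at an anchor, its points avoid $X$, and its balls avoid $W\cap U$. Such a certificate holds in $\omega^\pi$ exactly when $\sigma$ holds in $\omega$. Apply Lemma 7 to this family and the indicator of $E$. Averaging and using (6) gives (5). ∎

**Proof of Proposition 12.** We may assume that $A$ is large. We use induction on $N$, with Lemma 13 as the base.

A ring that is not regular has a vertex $x$ with $V(x)>\Lambda$, or with more than $\Lambda^3$ black points within distance $4\Lambda^{1/d}$. The number of other black points within that distance is Poisson with mean at most $4\Lambda^{3/2}$. By Lemma 3 and (4), such rings contribute at most $N^Ce^{-\Lambda/8}$. Regular dense rings are covered by Lemma 16.

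Suppose the ring is regular and not dense. Then some strand has $3\Lambda^6$ consecutive edges that include no end of a long chord. Number them from $1$. Among the chords within this stretch, choose a maximal one containing the edges $3\Lambda,3\Lambda+1$, and a maximal one containing the edges $2\Lambda^6,2\Lambda^6+1$. Delete both intervals.

Between them lies a clean path, from $x$ to $y$ say. By maximality, and since the stretch has no long chords, the rest of the ring is disjoint from this path. With one jump at each end, the rest of the ring witnesses that $y\in\mathcal R_N(x)$. The certificates witnessing this form an open family.

By the Mecke formula and Lemma 14, the probability that $o$ plays the role of $x$ is at most $\Lambda^{-m}\mathbb E|\mathcal R_N(o)|$. By (4), these rings contribute at most $N^C\Lambda^{-m/2}$. This is at most $N^{-A-1}$ if $m$ is large in terms of $A$. The three contributions add up to at most $N^{-A}$. ∎

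We now fix $A$ to be an absolute constant large enough for the next two subsections, and fix $m$ accordingly.

### 3.3 The upper bound

Call a measure $M$ on $\mathbb R^d\times\mathbb R^d$ *small* if $\int(1+\|u-v\|^2)\,dM(u,v)\le e^{-cd}$.

**Proposition 17.** *If $t$ is good, then $t^2Q\le t^2\tau\otimes\tau+M*(T\otimes T)$ for a small measure $M$.*

We will check smallness as follows. If $\pi$ is an $N$-path through the origin, then $\nu_\pi$ has mass at most $3N^2$ and is supported within distance $N^2$ of the origin. So for two such paths,
$$\int(1+\|u-v\|^2)\,d(\nu_\pi\otimes\nu_{\pi'})\le45N^8.$$
Suppose that $M$ is a mixture of such products, and that those whose larger rank is $N$ have total weight $w_N$. Then $M$ is small provided that
$$w_N\le N^Ce^{-cd}\quad(N\ge d^2),\qquad\quad w_N\le N^{-10}\quad(N>2d^2). \tag{7}$$
Indeed, split $\sum_NN^8w_N$ at $N=e^{c'd}$ for a small $c'$.

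We also use the following elementary fact.

**(♦)** Two balls of radius $r$ whose centres are at least $1/2$ apart intersect in a set of volume at most $(r^2-1/16)^{d/2}$.

A *loop* is a path with at least two edges whose first and last balls intersect. If it has exactly two edges, we require this intersection to have volume larger than $0.98^d$.

**Lemma 18.** *For good $t$ and $N\ge d^2$, the probability that $o$ is a vertex of a loop of rank at most $N$ is at most $N^Ce^{-cd}$.*

**Proof.** By (3), it suffices to treat loops starting at $o$. Put $\varepsilon=10^{-6}$. We may assume $N^{1/d}\le1+\varepsilon$, since otherwise the bound is trivial.

Let $e,e'$ be the vectors of the first and last edges. If there are at least three edges, let $w$ be the vector of the second edge, and let $s$ be the displacement along the edges between the second and the last. By the Mecke formula, the intensity of the tuples $(e,w,s,e')$ is at most $t\psi_N\otimes t\psi_N\otimes T_N\otimes t\psi_N$. For two edges, put $w=s=0$ and use $t\psi_N\otimes t\psi_N$.

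Let $y=s+(e+e')/2$. The tuples with $\min(\|e\|,\|e'\|)\le2(1-\varepsilon)$ have mass at most $N^C(1-\varepsilon)^d$. Those with $\|y\|\le1/2$ have mass at most $N^C2^{-d}$, as we see by integrating over $e'$ first.

For all other tuples, the parallelogram law puts the centres of the first and last balls within $2\sqrt\varepsilon$ of the midpoints of their edges. So these balls lie within distance $\rho=1.003$ of the midpoints. The two midpoints differ by $w+y$.

If there are two edges, (♦) bounds the overlap by $(\rho^2-1/16)^{d/2}<0.98^d$, so the path is not a loop. Otherwise we need both $\|w\|<2\rho$ and $\|w+y\|<2\rho$. By (♦), such $w$ have $dx$-measure at most $(\rho^2-1/64)^{d/2}\le e^{-cd}$. ∎

**Proof of Proposition 17.** The measure $t^2Q$ is the intensity of the pairs $a,b\in B$ for which $o$ is pivotal. For such a pair, choose paths from $o$ to $a$ and to $b$, with balls $\beta_i$ and $\beta'_j$. They share no vertex other than $o$.

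By Lemma 8, the pairs for which $\bigcup\beta_i\cap\bigcup\beta'_j$ has volume at most $0.98^d$ have intensity at most
$$\exp(0.98^d)\,t^2\tau\otimes\tau\le t^2\tau\otimes\tau+2\cdot0.98^d\,T\otimes T.$$

For any other pair, choose intersecting balls $\beta_i,\beta'_j$ with $i+j$ maximal. Let $x,x'$ be the far endpoints of the corresponding edges. Then $x$ and $x'$ are the ends of a loop through $o$, and they are joined to $a$ and $b$ by disjoint paths.

Let $\pi(x,x')$ be the first loop from $x$ to $x'$ through $o$. By Lemma 7 and part 2 of Lemma 9, these pairs have intensity at most $M_1*(T\otimes T)$, where
$$M_1=\mathbb E\sum_{x,x'}\nu_{\pi(x,x')}\otimes\nu_{\pi(x,x')}.$$

Let $E_N$ be the event that $o$ is a vertex of a loop of rank exactly $N$. The weights of $M_1$ satisfy
$$w_N\le\mathbb E[|\mathcal N_N(o)|^2;E_N]\le N^C\,\mathbb P(E_N)^{1/2}.$$
Lemma 18 gives the first bound in (7).

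For $N>2d^2$, a loop of rank $N$ either has a ball of volume larger than $N/2$, or has $N$ edges and is an $N$-ring. So $\mathbb P(E_N)\le N^Ce^{-N/16}+N^{-A}$ by (3) and Proposition 12. As $A$ is large, this gives the second bound in (7). Take $M=M_1+2\cdot0.98^d\,\delta_{(o,o)}$. ∎

### 3.4 The lower bound

**Proposition 19.** *If $t$ is good, then $t^2Q\ge t^2\tau\otimes\tau-M'*(T\otimes T)$ for a small measure $M'$.*

**Proof.** Let $o'$ be the origin of the second layer, and let $\mathcal C'$ be its cluster. We use two families of paths.

* In the first layer, $\pi(z)$ is the first path from $o$ to the added point $z$ that has at least two edges, if there is one.
* In the second layer, $\pi'(x,y)$ is the first path from $o'$ whose last edge goes from $x$ to $y$, if there is one. Its last ball is $\beta(x,y)$, and we put $\lambda_{xy}=\delta_y+\mathrm{vol}|_{\beta(x,y)}$, viewed as a measure on $\mathbb R^d$.

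*Splicing the layers.* Fix $a$ and $b$. In the first layer, add only $a$. Let $S$ be the union of all vacant balls containing a point of its cluster. This set is bounded because $t<t_c$. An added point is joined to $a$ exactly when it lies in $S$.

Changing the configuration outside $\overline S$ does not change the vacant balls containing a point $x$ of the cluster. Indeed, if a ball containing $x$ contains a white point, then shrinking the ball towards $x$ shows that it contains a white point of $\overline S$. Hence the cluster and $S$ are unchanged too, and the strong Markov property applies to $\overline S$.

We also have $\mathrm{vol}(\overline S\setminus S)=0$. This is because inversion at $x$ turns the complement of the union of the vacant balls containing $x$ into a convex set, apart from the centre of inversion.

With probability $\tau(a)\tau(b)$ we have $o\in S$ and there is a path $\gamma$ from $o'$ to $b$ in the second layer. Choose $\gamma$ using that layer only, and give each of its edges $(x,y)$ the ball $\beta(x,y)$.

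Form a new configuration from the first layer on $\overline S$ and the second layer off $\overline S$. It has the law of a single layer. In it, $o$ is pivotal for $a,b$, unless for some edge $(x,y)$ of $\gamma$ either $y\in\overline S$, or $\beta(x,y)\cap\overline S$ contains a white point of the first layer.

Take a union bound and apply the Mecke formula to that white point, noting that its removal can only enlarge $S$. For almost all $a,b$ we get
$$\tau(a)\tau(b)-Q(a,b)\le\mathbb E\sum_{(x,y)\in\gamma}\int\mathbb P(o,z\in S)\,\lambda_{xy}(dz).$$

*Separating the tails.* Multiply by $t^2h(a,b)$, with $h\ge0$, and integrate. The Mecke formula turns $a$ and $b$ into black points. If $o,z\in S$, then $\pi(z)$ exists and $a\in\mathcal C$. Therefore
$$t^2\iint h\cdot(\tau\otimes\tau-Q)\le\mathbb E\sum_{(x,y)}\int\lambda_{xy}(dz)\,\mathbf 1_{\{\pi(z)\text{ exists}\}}\sum_{a\in\mathcal C,\ b\in\mathcal C'}h(a,b),$$
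where the first sum is over all pairs for which $\pi'(x,y)$ exists. Apply Lemma 7 and part 1 of Lemma 9 in each layer. This proves the required inequality with
$$M'=\mathbb E\sum_{(x,y)}\int\lambda_{xy}(dz)\,\mathbf 1_{\{\pi(z)\text{ exists}\}}\;\nu_{\pi(z)}\otimes\nu_{\pi'(x,y)}.$$

*The first bound in (7).* Let $\lambda$ be the sum of the $\lambda_{xy}$ over the pairs for which $\pi'(x,y)$ has rank at most $N$. Its mass is at most $2N|\mathcal N_N(o')|^2$. So $w_N\le N^C$, and we may assume $N\le2^d$. By independence of the layers, $w_N\le\mathbb E\int f\,d\lambda$, where
$$f(z):=\mathbb P(\pi(z)\text{ has rank at most }N)\le t(\psi_N*\psi_N*T_N)(z).$$

We have $\psi_N*\psi_N\le N$ everywhere. By (♦), also $(\psi_N*\psi_N)(y)\le N(255/256)^{d/2}$ for $\|y\|\ge1/2$. If $\|z\|>1/2$, then $T_N$ gives mass at most $2^{-d}$ to the ball of radius $1/2$ around $z$. Hence $f(z)\le N^Ce^{-cd}$ for such $z$.

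The set $\{\|z\|\le1/2\}$ has volume $2^{-d}$. If it contains $Y$ black points of the second layer other than $o'$, its $\lambda$-mass is at most
$$2^{-d}|\mathcal N_N(o')|^2+Y|\mathcal N_N(o')|.$$
By Cauchy-Schwarz, this has expectation at most $N^Ce^{-cd}$.

*The second bound in (7).* Suppose the larger rank of $\pi(z)$ and $\pi'(x,y)$ is $N>2d^2$. If one of their balls has volume larger than $N/2$, then $V>N/2$ at some point of $\mathcal N_N(o)\cup\mathcal N_N(o')$.

Otherwise, one of the two paths has $N$ edges. All their edges are shorter than $2(N/2)^{1/d}$, and so is $\|y-z\|$. Remove the first and last edges of $\pi(z)$, discarding it altogether if no edge is left. Together with $\pi'(x,y)$, what remains is an $N'$-ring through $o'$ with $N'\ge N-1$.

By (3) and Proposition 12, the probability that either outcome occurs for some $x,y,z$ is at most
$$N^Ce^{-N/16}+\sum_{N'\ge N-1}(N')^{-A}.$$
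Cauchy-Schwarz and the bound on the mass of $\lambda$ now give $w_N\le N^{-10}$. ∎

**Proof of Proposition 6.** Push the inequalities of Propositions 17 and 19 forward under $(a,b)\mapsto b-a$. Use (1) and the symmetry of $\tau$. The measure $H$ is the image of $M+M'$. ∎

### 3.5 Reaching the critical point

Put $t_0=e^{-c_0d/4}$, $\eta=t_0^2$ and $\eta_1=d^3t_0$.

**Proposition 20.** *Every $0<t<t_c$ is good. Moreover $t_c=1+O(\eta_1)$, and $\chi(t)=(1+O(\eta_1))/(t_c-t)$ uniformly in $t<t_c$.*

We begin with some observations. Corollary 10 gives $\chi(t)\le1/(1-d^3t)$ for $t<\min(t_c,d^{-3})$. By (2), it follows that $t_0<t_c$ and $\chi(t_0)=1+O(\eta_1)$. In particular, (G1) and (G2) hold with room to spare at $t_0$.

The best constants in (G1) and (G2) are nondecreasing in $t$, and by (1) they are continuous on $[0,t_c)$. So the supremum $t^*$ of the good $t$ exceeds $t_0$, and every $0<t<t^*$ is good.

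For $t\in[t_0,t^*)$, Proposition 6 provides a measure $J=H/t^2$ with
$$|\tau'-\tau*\tau|\le J*T*T,\qquad\int(1+\|x\|^2)\,dJ\le\eta. \tag{8}$$
The mass of $T$ is at most $3\chi$. Integrating (8) gives
$$|\chi'-\chi^2|\le9\eta\chi^2,\qquad1/\chi(t)=1-t+O(\eta_1). \tag{9}$$
In particular $t^*\le1+O(\eta_1)<2$. Write $\hat\tau(\xi)=\int e^{i\xi\cdot x}\tau(x)\,dx$.

**Lemma 21.** *If $t<t^*$ and $\chi\ge d^{48}$, then $|\hat\tau(\xi)|\le\chi/d$ whenever $\|\xi\|\ge\chi^{-1/16}$.*

**Proof.** Fix $\xi\ne0$. Put $w=\min(1,\|\xi\|^2)$, and write $[\mu]=\int(1-\cos\xi\cdot x)\,d\mu$ for a measure $\mu$. We follow the evolution of
$$f(t)=[\tau]/\chi=1-\hat\tau(\xi)/\chi\in[0,2].$$

We have $\tau\ge e^{-1}$ on the ball of radius $2$, which has $dx$-measure at least $1/(2d^2)$. A one-dimensional marginal of the uniform distribution on this ball has density at least $c\sqrt d$ on $[-d^{-1/2},d^{-1/2}]$. Hence $f(t_0)\ge cd^{-3}w\ge d^{-4}w$.

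For real $a_1,a_2,a_3$ we have $1-\cos(a_1+a_2+a_3)\le3\sum_i(1-\cos a_i)$. Since $[J]\le2\eta w$ and $[T]\le2\chi f$, this gives
$$[J*T*T]\le\eta\chi^2(54w+36f).$$
Also $[\tau*\tau]=\chi^2f(2-f)$. By (8) and (9),
$$|f'-\chi f(1-f)|\le54\eta\chi(f+w).$$
Put $\eta_2=200d^4\eta$. When $f\ge d^{-4}w/2$, the right side is at most $\eta_2\chi f$. So $f'>0$ whenever $d^{-4}w/2\le f\le d^{-4}w$. It follows that $f\ge d^{-4}w$ throughout $[t_0,t^*)$.

The function $y=1/f-1$ therefore satisfies $|y'+\chi y|\le\eta_2\chi(1+|y|)$. Hence $|y|'\le\chi(\eta_2-|y|/2)$ almost everywhere. By (9), $\int_{t_0}^t\chi\ge\frac12\log\chi(t)$ once $\chi(t)\ge d$. Gronwall's inequality gives
$$|\hat\tau(\xi)|/\chi=f|y|\le2d^4w^{-1}\chi^{-1/4}+4\eta_2.$$
Under our assumptions $w\ge\chi^{-1/8}$, so this is at most $2d^{-2}+4\eta_2\le1/d$. ∎

**Proof of Proposition 20.** We improve both (G1) and (G2), uniformly for $t\in[t_0,t^*)$. By continuity, and since $t^*<2$, this forces $t^*=t_c$.

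If $ut\le t_0$, then $\chi(ut)=1+O(\eta_1)$. Otherwise (9) gives
$$\frac1{\chi(ut)}\ge\frac1{\chi(t)}+(1-9\eta)(1-u)t\ge(1-u)(1-O(\eta_1)).$$
So (G1) holds with $3/2$ in place of $2$.

For (G2), let $g\ge0$ satisfy $\|g\|_1+\|g\|_2=1$, and put $a_j(t)=\|g*T^{*j}\|_2$. As long as $\chi\le d^{48}$ we have $a_j\le(3d^{48})^j$.

Beyond that point $t\ge1/2$ by (9), so $\tau\le2T\le2T*T$. Then (8) gives
$$T'=\tau+t\tau'\le(10\delta_o+2J)*T*T,$$
and hence
$$a_j'\le11j\,a_{j+1}. \tag{10}$$

Let $\kappa_d$ be the Lebesgue measure of the unit ball. The Plancherel measure dual to $dx$ is $\kappa_dD(2\pi)^{-d}$ times Lebesgue measure. By Lemma 3, it gives mass at most $\chi^{-d/16}$ to the ball $\{\|\xi\|<\chi^{-1/16}\}$. Outside this ball, Lemma 21 gives $|\hat T|\le3\chi/d$. Therefore
$$a_{m+3}\le\frac{3\chi}d\,a_{m+2}+(3\chi)^{m+3}\chi^{-d/32}\le\frac{3\chi}d\,a_{m+2}+1.$$
With (9) and (10), this yields
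$$a_{m+2}'\le\frac{\chi'}{2\chi}\,a_{m+2}+C_m,$$
so that $a_{m+2}\le d^{C_m}\chi^{1/2}$. By (9),
$$\int_{t_0}^{t^*}\chi^{1/2}\,dt\le2\int_1^\infty s^{-3/2}\,ds=4.$$
One more application of (10) gives $a_{m+1}\le d^{C_m}\le2^{d-1}$, which improves (G2).

Thus $t^*=t_c$. The remaining claims follow by integrating (9) up to $t_c$ and using (2). For $t<t_0$, both $\chi(t)$ and $t_c-t$ equal $1+O(\eta_1)$. ∎

### 3.6 The main results

**Proof of Theorem 2.** We have $p_c=t_c/(D+t_c)$ and $D\ge2^d$, so Proposition 20 gives the first claim. It also gives
$$\mathbb E_p|\mathcal C|=1+t\chi(t)=(1+O(\eta_1))\frac{t_c}{t_c-t}=(1+O(\eta_1))\frac{p_c(1-p)}{p_c-p}.$$
Finally, $1-p=1+O(2^{-d})$. ∎

**Proof of Theorem 1.** Part 1 is contained in Theorem 2. For parts 2 and 3 it suffices to consider $p$ near $p_c$ and $n$ large.

Apply Lemma 5 with $p=p_c-n^{-1/2}$ and $q=p_c$. Together with part 1 and Markov's inequality, this gives the upper bound in part 3. Taking $p=p_c-s$, $q=p_c+s$ and $n\to\infty$ gives the upper bound in part 2. The lower bound in part 2 comes from Theorem 4.

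Next take $p=p_c$ and $q=p_c+\kappa n^{-1/2}$. By the upper bound in part 3, $\mathbb E_{p_c}\min(|\mathcal C|,n)\le C_d\sqrt n$. So Theorem 4 and Lemma 5 give
$$c_d\kappa n^{-1/2}\le2\,\mathbb P_{p_c}(|\mathcal C|\ge n)+C_d\kappa^2n^{-1/2}.$$
For small $\kappa$ this is the lower bound in part 3.

By Corollary 10, $\tau\le K*T$ with $K\in L^1\cap L^2$. Since $T\ge\delta_o$, applying (G2) to $K$ and to $K*K$ bounds $\|\tau\|_2$ and $\|\tau*\tau\|_2$ uniformly in $t<t_c$. The triangle integral is at most the product of these norms. A path uses finitely many points, so $\tau_t\nearrow\tau_{t_c}$ as $t\nearrow t_c$. Monotone convergence gives part 4. ∎

## 4 Suggestions for further work

Our proof needs an extremely large dimension, and we have not tried to optimise it. The analogy with Bernoulli percolation suggests the following.

**Conjecture 22.** *The conclusions of Theorem 1 hold for every $d>6$.*

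We use only weak information about the spatial decay of $\tau$, and do not obtain its exact order.

**Problem 23.** *Show that for large $d$, at $p=p_c$, we have $\tau(x)\asymp\|x\|^{2-d}$ as $\|x\|\to\infty$, and that $\mathcal C$ reaches distance $R$ with probability of order $R^{-2}$.*

It would also be interesting to know the true size of the error in Theorem 2.

**Problem 24.** *Determine the exponential rate at which $p_cD-1$ tends to zero.*
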